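\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Simplices that arise from minimal actions of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We say that a group $G$ {\em realizes} a Choquet simplex if it is the simplex of invariant probability measures of a free minimal action of $G$ on the Cantor set. We determine the simplices realized by each countably infinite group. A group without Kazhdan's property (T) realizes every metrizable Choquet simplex, and a group with property (T) realizes exactly the Bauer simplices. Our actions are built from ordered Bratteli diagrams, with slowly varying functions taking the place of the Vershik map. Unwanted invariant measures are removed by adding coordinates that satisfy balance relations. We also show that a minimal, uniquely ergodic Cantor action which is not strongly ergodic has almost one-to-one extensions with any prescribed simplex.
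\end{abstract}
\maketitle

\section{Introduction}

When a countable group $G$ acts on a compact metrizable space $X$, the invariant probability measures, if there are any, form a {\em Choquet simplex} $M(X)$ whose extreme points are the ergodic measures. A {\em minimal} action has no proper closed invariant part, and one can ask how far this restricts the shape of $M(X)$. The problem we address is to determine, for a given $G$, which simplices it {\em realizes} (Definition \ref{realize}), that is, which ones occur for its free minimal actions on the Cantor set.

Downarowicz \cite{dow} proved that $\Z$ realizes every metrizable simplex, and Gjerde and Johansen \cite{gj} obtained his theorem from ordered Bratteli diagrams. It was extended to residually finite amenable groups in \cite{cp}, and to congruent monotileable amenable groups in \cite{cc}. For general amenable groups it can be derived from the theorems of Frej and Huczek \cite{fh1,fh2} on minimal models and faces; see \cite{gl} for recent work on the finer structure of $M(X)$ in that setting. These constructions rest on tilings by F{\o}lner sets. Much less is known without amenability. Weiss \cite{weiss} showed that free measure preserving actions have minimal models, and Elek \cite{elek} showed that every countable group has a free minimal Cantor action with an invariant measure. Neither result describes $M(X)$. Cecchi Bernales, Cortez and G\'omez \cite{ccg} constructed Toeplitz subshifts with several prescribed ergodic measures over any residually finite group, and discussed the obstacles in the non-amenable case. One obstruction is due to Glasner and Weiss \cite{gw}: if $G$ has property (T), then $M(X)$ is a {\em Bauer} simplex, meaning that its extreme points form a closed set.

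Our main result, Theorem \ref{main}, says that there is no other obstruction. {\em A countably infinite group without property (T) realizes every metrizable simplex, and one with property (T) realizes every metrizable Bauer simplex.} The new case is that of non-amenable groups, although the proof covers amenable groups too.

Parts of the proof loosely resemble a construction of Bezuglyi and Yassawi \cite{by}. They begin with an unordered Bratteli diagram and fix part of the order in advance, its {\em skeleton}. They then show that {\em balance relations}, which equate what enters and what leaves certain classes of vertices, govern whether the order can be completed to give a homeomorphism. We use no theorem of \cite{by}, but we borrow both terms for groups that have no successor map. In Section \ref{balanced_section} our balance relations are conditions on a bounded flow along the orbits. Recording such flows as new coordinates removes all invariant measures outside a {\em balanced} set (Definition \ref{balanced}). In Section \ref{characterization} we order a diagram that represents the simplex, and we let slowly varying functions choose its edges. A skeleton shared by all vertices of a level makes the resulting action minimal.

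Several ingredients have known sources. The relation between spectral gap and invariant means goes back to Rosenblatt \cite{ros} and Schmidt \cite{sch}, and bounded flows on non-amenable spaces were used by Block and Weinberger \cite{bw}. The perturbation argument in Proposition \ref{seed} is standard in ergodic optimization \cite{jen}. The overwriting in Proposition \ref{minimal_model} follows Williams \cite{wil} and Furstenberg and Weiss \cite{fw}. Passing from almost invariant sets to an approximately finite structure is an idea of Jones and Schmidt \cite{js}.

The last section gives consequences for property (T) and for extensions of odometers. We add two remarks on scope. All simplices in this paper are nonempty and metrizable. Our actions are on the Cantor set, and we do not decide whether they can always be taken to be subshifts over a finite alphabet.

\section{Definitions and notation}

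\subsection{Actions and invariant measures}

Throughout, $G$ is a countably infinite group with identity $1$. A {\em $G$-space} is a nonempty compact metrizable space on which $G$ acts by homeomorphisms. It is {\em free} if no $g\neq 1$ has a fixed point, and {\em minimal} if every orbit is dense. We write $M(X)$ for the set of invariant Borel probability measures on $X$, with the weak* topology. A measure is {\em essentially free} if the fixed points of each $g\neq 1$ form a null set. The group acts on any product $B^G$ by $(ga)(h)=a(hg)$.

\begin{definition}\label{realize}
The group $G$ {\em realizes} a simplex $K$ if there is a free, minimal, zero-dimensional $G$-space $X$ such that $M(X)$ is affinely homeomorphic to $K$.
\end{definition}

Such an $X$ is infinite and minimal, so it has no isolated points and is a Cantor set.

An ergodic measure $\mu$ is {\em strongly ergodic} if there is no sequence of Borel sets $C_k$ such that $\mu(gC_k\triangle C_k)\to 0$ for all $g$ and $\mu(C_k)$ converges to a number in $(0,1)$.

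We use the mean ergodic theorem in the following form. If $\mu$ is ergodic, $h_1,\dots,h_r\in L^2(\mu)$ and $\eta>0$, then there is a finitely supported probability $p$ on $G$ with
\begin{equation}\label{met}
\sum_{i=1}^r\Big\|\sum_g p(g)\,h_i\circ g-\int h_i\,d\mu\Big\|_1<\eta .
\end{equation}
Indeed, the element of least norm in the closed convex hull of the orbit of $(h_1,\dots,h_r)$ in $L^2(\mu)^r$ is invariant, so its components are constant.

\subsection{Simplices and Bratteli diagrams}

For a finite set $V_n$, let $\Delta_n$ be the simplex of probability vectors on $V_n$, with the $\ell^1$ norm. We identify $V_n$ with the extreme points of $\Delta_n$. An affine map $A_n:\Delta_{n+1}\to\Delta_n$ is given by a stochastic matrix, and so it does not increase distances. We regard these matrices as the normalized incidence matrices of a Bratteli diagram with levels $V_n$.

We shall need the following three theorems.

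\begin{theorem}[Lazar and Lindenstrauss \cite{ll}]\label{LL}
Every simplex is affinely homeomorphic to the inverse limit of a sequence $(\Delta_n,A_n)$ as above.
\end{theorem}

\begin{theorem}[Glasner and Weiss \cite{gw}]\label{GW}
If $G$ has property (T), then $M(X)$ is empty or a Bauer simplex for every $G$-space $X$. If $G$ does not have property (T), then the ergodic measures are dense in $M(\{0,1\}^G)$.
\end{theorem}

\begin{theorem}[Weiss \cite{weiss}]\label{W}
Every essentially free, ergodic action of $G$ on a standard probability space is isomorphic to some $(\Om,\beta)$, where $\Om$ is a minimal $G$-space and $\beta\in M(\Om)$.
\end{theorem}

\subsection{Adding coordinates}\label{adding}

Let $Z$ be a $G$-space and let $\cK\subset M(Z)$ be nonempty, compact and convex. Suppose that we are given countably many locally constant maps $\varphi_i:U_i\to B_i$, where $B_i$ is finite and $U_i\subset Z$ is open with $\nu(U_i)=1$ for all $\nu\in\cK$. Set
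\[
Z_0=\bigcap_{i,g}g^{-1}U_i,\qquad \Phi(z)=\big(z,(\varphi_i(gz))_{i,g}\big)\quad (z\in Z_0).
\]
Let $X$ be the closure of $\Phi(Z_0)$ in $Z\times\prod_iB_i^G$, and let $\pi:X\to Z$ be the projection. We say that the $G$-space $X$ is obtained by {\em adding the coordinates} $\varphi_i$. Each $\varphi_i$ extends to a continuous function on $X$, namely the coordinate $(i,1)$.

\begin{lemma}\label{coordinates}
The map $\pi_*$ is an affine homeomorphism of $\{m\in M(X):\pi_*m\in\cK\}$ onto $\cK$, and for each such $m$ the map $\pi:(X,m)\to(Z,\pi_*m)$ is an isomorphism. If $Z$ is minimal, then so is $X$.
\end{lemma}

\begin{proof}
Since the $\varphi_i$ are locally constant, $\pi^{-1}(z)=\{\Phi(z)\}$ for $z\in Z_0$. The set $Z_0$ has full measure for each $\nu\in\cK$, so $\Phi_*\nu$ is the only lift of $\nu$. Thus $\pi_*$ is a continuous affine bijection between the two compact sets. If $Z$ is minimal, then any nonempty closed invariant subset of $X$ projects onto $Z$, and hence contains $\Phi(Z_0)$.
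\end{proof}

\section{Balanced sets of measures}\label{balanced_section}

\subsection{Definition and examples}

\begin{definition}\label{balanced}
Let $Y$ be a $G$-space and let $\cK\subset M(Y)$ be nonempty, compact and convex. An {\em almost invariant sequence over $\cK$} is a sequence $(\nu_k,\rho_k)$, where $\nu_k\in\cK$, the function $\rho_k$ is a probability density with respect to $\nu_k$, and
\[
\|\rho_k\circ g-\rho_k\|_{L^1(\nu_k)}\to0\quad\mbox{for all }g\in G.
\]
We call $\cK$ {\em balanced} if, for every such sequence, all cluster points of $(\rho_k\nu_k)$ belong to $\cK$.
\end{definition}

These cluster points are always invariant. Our first examples come from the spectral gap of Bernoulli shifts.

\begin{lemma}\label{gap}
Let $G$ be non-amenable. There are a finite set $S_0\subset G$ and a constant $\kappa$ with the following property. Let $(\Om,\beta)$ be isomorphic to a Bernoulli shift, let $(Y,\nu)$ be any probability measure preserving action, and let $\rho$ be a probability density for $\beta\times\nu$. Then $\ol\rho(y)=\int\rho(\om,y)\,d\beta(\om)$ satisfies
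\[
\|\rho-\ol\rho\|_1\leq 4\Big(\kappa\sum_{s\in S_0}\|\rho\circ s-\rho\|_1\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By non-amenability there are $S_0$ and $\kappa$ such that $\|\xi\|^2\leq\kappa\sum_{s\in S_0}\|s\xi-\xi\|^2$ for every vector $\xi$ in any multiple of the regular representation. The space $L^2_0(\beta)$ embeds in such a multiple (see \cite[Chapter 2]{kl}). By Fell's absorption principle, so does $L^2_0(\beta)\otimes L^2(\nu)$. Put $h=\sqrt\rho$, and let $\ol h$ be its average over $\Om$. Then
\[
\|h-\ol h\|_2^2\leq\kappa\sum_{s\in S_0}\|h\circ s-h\|_2^2\leq\kappa\sum_{s\in S_0}\|\rho\circ s-\rho\|_1 .
\]
Since $\ol h^{\,2}$ depends only on $y$, we have $\|\rho-\ol\rho\|_1\leq2\|\rho-\ol h^{\,2}\|_1\leq4\|h-\ol h\|_2$.
\end{proof}

In the rest of this subsection $Y=(\{0,1\}^{\N})^G$. We write $y_j(g)$ for the coordinates of $y\in Y$, and call $j$ the {\em track} and $g$ the {\em site}.

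\begin{proposition}\label{bauer}
If $G$ is non-amenable, then every Bauer simplex is affinely homeomorphic to a balanced subset of $M(Y)$.
\end{proposition}

\begin{proof}
A Bauer simplex is the simplex of probability measures $\lambda$ on a compact metrizable space $E$, and we may take $E\subset[0,1]^{\N}$. For $e\in E$, let $\beta_e$ be the measure that makes the coordinates $y_j(g)$ independent, with $\beta_e(y_j(g)=1)=e_j$. The map $\lambda\mapsto\nu_\lambda=\int\beta_e\,d\lambda(e)$ is affine and continuous. It is injective: as $G$ is infinite, every moment of $\lambda$ is the $\nu_\lambda$-measure of a cylinder set. Let $\cK$ be its image.

Let $\beta$ be Lebesgue measure on $([0,1]^{\N})^G$, and let $G$ act trivially on $E$. Then $\nu_\lambda$ is the image of $\beta\times\lambda$ under the equivariant map that sets $y_j(g)=1$ exactly when $\om_j(g)<e_j$. Given an almost invariant sequence $(\nu_{\lambda_k},\rho_k)$, lift $\rho_k$ by this map and apply Lemma \ref{gap}. We obtain probability densities $\ol\rho_k$ on $E$ with $\|\rho_k\nu_{\lambda_k}-\nu_{\ol\rho_k\lambda_k}\|\to0$. Hence all cluster points lie in $\cK$.
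\end{proof}

A second source of balanced sets is minimization. For $f\in C(Y)$, put
\[
e(f)=\min_{\nu\in M(Y)}\int f\,d\nu ,
\]
and let $M_f$ be the set of invariant measures that attain the minimum. It is a closed face of $M(Y)$. A function is {\em local} if it depends on finitely many coordinates.

\begin{lemma}\label{minimizers}
Let $f=\sum_nf_n$, where $f_n$ is local and depends only on sites in the nonempty finite set $W_n$. If $\sum_n|W_n|\,\|f_n\|_\infty<\infty$, then $M_f$ is balanced.
\end{lemma}

\begin{proof}
Let $\nu\in M_f$ and let $A\subset Y$ be a Borel set. For $y,y'\in Y$, define $y''$ by setting $y''(g)=y'(g)$ if $gy\in A$, and $y''(g)=y(g)$ otherwise. This map is equivariant, so the image of $\nu\times\nu$ is invariant. If $1_A(gy)=1_A(y)$ for all $g\in W_n$, then
\[
f_n(y'')=1_A(y)f_n(y')+1_{Y\setminus A}(y)f_n(y).
\]
In any case the two sides differ by at most $2\|f_n\|_\infty$. Summing over $n$ and integrating, we get
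\[
e(f)\leq\nu(A)e(f)+\int_{Y\setminus A}f\,d\nu+2\sum_n\|f_n\|_\infty\sum_{g\in W_n}\nu(A\triangle g^{-1}A).
\]
As $\int f\,d\nu=e(f)$, this bounds $\int_Af\,d\nu$ by $\nu(A)e(f)$ plus the last term. Now let $\rho$ be a probability density. Take $A=\{\rho>t\}$ and integrate over $t>0$ to obtain
\[
\int f\rho\,d\nu\leq e(f)+2\sum_n\|f_n\|_\infty\sum_{g\in W_n}\|\rho\circ g-\rho\|_1 .
\]
Along an almost invariant sequence over $M_f$, the last term tends to zero by dominated convergence. So every cluster point is an invariant measure that minimizes $f$.
\end{proof}

\begin{proposition}\label{seed}
If $G$ does not have property (T), then there is $\nu\in M(Y)$ which is ergodic, essentially free and not strongly ergodic, and such that $\{\nu\}$ is balanced.
\end{proposition}

\begin{proof}
We start with three observations.

(a) If $M_f$ lies in an open subset of $M(Y)$, then so does $M_{f'}$ for all $f'$ that are uniformly close to $f$. This follows from the compactness of $M(Y)$.

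(b) For $f,h\in C(Y)$ there are arbitrarily small $t>0$ such that $\int h\,d\nu$ is constant on $M_{f+th}$. Indeed, $t\mapsto e(f+th)$ is concave, and for $\nu\in M_{f+th}$ the number $\int h\,d\nu$ is the slope of a supporting line at $t$. So any point of differentiability will do.

(c) If $f$ and $h$ are local and use disjoint sets of tracks, and $t>0$, then $M_{f+th}\subset M_h$. This is because a product measure minimizes $f$ and $h$ simultaneously.

We shall find $f$ as in Lemma \ref{minimizers} such that, for every $k\geq1$, the following hold:
\begin{enumerate}
\item for each clopen set $Q$ there is $c$ such that $|\nu(Q)-c|<1/k$ for all $\nu\in M_f$;
\item for each $g\neq1$ there is a clopen set containing the fixed points of $g$, whose measure is less than $1/k$ for all $\nu\in M_f$;
\item for each finite $F\subset G$ there is a clopen set $C$ such that, for all $\nu\in M_f$, we have $|\nu(C)-\frac12|<1/k$ and $\sum_{s\in F}\nu(C\triangle s^{-1}C)<1/k$.
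\end{enumerate}
These are countably many requirements, and each one places $M_f$ in an open set. We claim that, given a local function $f'$, any one of them can be met by $f'+th$, for some local $h$ and arbitrarily small $t>0$.

For (1), take $h=1_Q$ and use (b). For (2), choose $k$ tracks not used by $f'$, and let $h$ be the indicator of the event that $y_j(g)=y_j(1)$ on all of them. The uniform product measure shows that $e(h)\leq2^{-k}<1/k$, and we use (c). For (3), choose an unused track $j$, put $C=\{y_j(1)=1\}$, and let
\[
h(y)=\sum_{s\in F}|y_j(s)-y_j(1)|+\Big|\sum_gp(g)y_j(g)-\frac12\Big| .
\]
By Theorem \ref{GW} there are ergodic measures on $\{0,1\}^G$ arbitrarily close to the average of the two constant configurations. Applying \eqref{met} to one of them, we can choose the finitely supported probability $p$ so that $e(h)<1/k$. Then (c) gives (3), and the claim is proved.

Now enumerate the requirements, and meet the $n$-th by adding a term $f_n=th$ to $f_1+\dots+f_{n-1}$. Take the terms so small that $|W_n|\,\|f_n\|_\infty\leq2^{-n}$ and that, by (a), the tail of the series does not disturb any requirement already met. By (1), $M_f$ is a single measure $\nu$. It is ergodic since $M_f$ is a face. It is essentially free by (2), and not strongly ergodic by (3). Lemma \ref{minimizers} shows that $\{\nu\}$ is balanced.
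\end{proof}

\subsection{The balance relations}

Let $Z$ be a zero-dimensional $G$-space, and let $S\subset G$ be finite and symmetric, with $1\in S$. We think of a function $\varphi=(\varphi_s)_{s\in S}$ with values in $\R^S$ as a flow along the orbits, and put
\[
\dv\varphi(z)=\sum_{s\in S}\big(\varphi_s(sz)-\varphi_s(z)\big).
\]
We call an inequality $f+\dv\varphi\geq0$ a {\em balance relation} for $f$. If it holds everywhere with $\varphi$ continuous, then $f$ has nonnegative integral for every invariant measure.

\begin{lemma}\label{flow}
Let $\cK\subset M(Z)$ be balanced, and let $f$ be a locally constant function with $\int f\,d\nu>0$ for all $\nu\in\cK$. Then there are a set $S$ as above, an open set $U$ with $\nu(U)=1$ for all $\nu\in\cK$, and a locally constant $\varphi:U\to\R^S$ with finitely many values, such that
\begin{equation}\label{relation}
f(z)+\dv\varphi(z)\geq0\quad\mbox{whenever }Sz\subset U .
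\end{equation}
\end{lemma}

\begin{proof}
Choose $\e>0$ so that $f'=f-3\e$ still has positive integral for every measure in $\cK$.

(1) There are $S$ and $C>0$ such that
\begin{equation}\label{cut}
\int f'\rho\,d\nu+C\sum_{s\in S}\|\rho\circ s^{-1}-\rho\|_{L^1(\nu)}\geq0
\end{equation}
for all $\nu\in\cK$ and $0\leq\rho\in L^1(\nu)$. If not, let $S$ increase to $G$ and let $C\to\infty$. After normalization, the counterexamples form an almost invariant sequence over $\cK$ with $\int f'\rho_k\,d\nu_k<0$. A cluster point lies in $\cK$ and gives $f'$ a nonpositive integral, which is impossible.

(2) Let $\Psi$ be the convex set of locally constant maps $\psi:Z\to[-C,C]^S$. Let $\mathcal L$ be the compact convex set of pairs of measures $(\nu,\lambda)$ with $\nu\in\cK$ and $0\leq\lambda\leq\nu$. If $\lambda=\rho\nu$, then
\[
\int(f'+\dv\psi)\,d\lambda=\int f'\rho\,d\nu+\sum_{s\in S}\int\psi_s\,(\rho\circ s^{-1}-\rho)\,d\nu .
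\]
The supremum of this over $\psi\in\Psi$ is the left side of \eqref{cut}. The pairing is affine in each variable and continuous on $\mathcal L$, so the minimax theorem \cite{fan} gives
\[
\sup_{\psi\in\Psi}\ \min_{(\nu,\lambda)\in\mathcal L}\int(f'+\dv\psi)\,d\lambda\geq0 .
\]
In other words, for suitable $\psi$ the negative part of $f'+\dv\psi$ has arbitrarily small integral, uniformly over $\cK$.

(3) Choose integers $r_k\geq1$ with $2C|S|\sum_k1/r_k\leq\e$. By step (2) and Markov's inequality, there are $\psi^k\in\Psi$ such that the clopen sets $B_k=\{f'+\dv\psi^k<-\e\}$ satisfy $\nu(B_k)\leq|S|^{-r_k}/k$ for all $\nu\in\cK$. Put
\[
t_k=\frac1{r_k}\sum_{n=0}^{r_k-1}1_{S^nB_k},\qquad w_k=t_1\cdots t_{k-1}(1-t_k),\qquad U=\bigcup_k\{t_k=0\}.
\]
Then $t_k=1$ on $B_k$, and $|t_k(sz)-t_k(z)|\leq1/r_k$ for $s\in S$. Also $\nu(t_k>0)\leq1/k$, so the open set $U$ has full measure for each $\nu\in\cK$.

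On $U$ the $w_k$ form a locally finite partition of unity, and we let $\varphi=\sum_kw_k\psi^k$. The vector $(w_k(z))_k$ is the law of the first success in independent trials with failure probabilities $t_k(z)$. Coupling the trials shows that
\[
\sum_k|w_k(sz)-w_k(z)|\leq2\sum_k1/r_k\qquad(z,sz\in U).
\]
Since $w_k$ vanishes on $B_k$, it follows that if $Sz\subset U$, then
\[
f'(z)+\dv\varphi(z)\geq\sum_kw_k(z)\big(f'(z)+\dv\psi^k(z)\big)-\e\geq-2\e .
\]
Finally, $\varphi$ is bounded and locally constant. Rounding its entries to a finite set, with error at most $\e/(2|S|)$, changes $\dv\varphi$ by at most $\e$. This gives \eqref{relation}.
\end{proof}

\begin{proposition}\label{removal}
Let $Z$ be a zero-dimensional $G$-space, and let $\cK\subset M(Z)$ be a balanced set of essentially free measures. Then there are a free zero-dimensional $G$-space $X$ and a continuous equivariant map $\pi:X\to Z$ such that $\pi_*$ is an affine homeomorphism of $M(X)$ onto $\cK$. Each $(X,m)$ is isomorphic to $(Z,\pi_*m)$, and $X$ is minimal if $Z$ is.
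\end{proposition}

\begin{proof}
We add two countable families of coordinates, as in Section \ref{adding}. First, for each locally constant rational-valued $f$ that has positive integral on all of $\cK$, we add the flow given by Lemma \ref{flow}.

Second, let $g\neq1$. The open set $U_g=\{z:gz\neq z\}$ has full measure for each $\nu\in\cK$. Write it as a disjoint union of clopen sets $D_1,D_2,\dots$ with $gD_i\cap D_i=\emptyset$. Define $c_g:U_g\to\{0,1,2\}$ on these sets in turn, letting $c_g(z)$ be the least value not already assigned to $gz$ or $g^{-1}z$. Then $c_g$ is locally constant and $c_g(gz)\neq c_g(z)$. We add $c_g$ too.

The balance relations and the relations $c_g\circ g\neq c_g$ hold on the dense set $\Phi(Z_0)$, and hence on all of $X$. The latter show that $X$ is free. The former show that $\int f\,d\pi_*m\geq0$ for every $m\in M(X)$ and every $f$ in the first family. If $\pi_*m$ were not in $\cK$, the Hahn--Banach theorem and uniform approximation would give an $f$ in that family with $\int f\,d\pi_*m<0$. So $\pi_*M(X)\subset\cK$, and Lemma \ref{coordinates} completes the proof.
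\end{proof}

\subsection{Minimal models}

Adding coordinates preserves minimality. We can therefore make the action minimal first, without regard to extra invariant measures, and remove them afterwards.

\begin{proposition}\label{minimal_model}
Let $G$ be non-amenable, let $Y$ be a zero-dimensional $G$-space, and let $\cK\subset M(Y)$ be balanced. Then there are a free, minimal, zero-dimensional $G$-space $X$ and an affine homeomorphism $\cK\to M(X)$. The image of $\nu$ is isomorphic to the product of a Bernoulli shift with $(Y,\nu)$.
\end{proposition}

\begin{proof}
(1) By Theorem \ref{W}, the $(\frac12,\frac12)$-Bernoulli shift has a minimal model $(\Om,\beta)$. We may assume that $\Om$ is zero-dimensional. To see this, take a countable base of open sets with $\beta$-null boundaries, and add their indicator functions, defined off the boundaries, as coordinates. The new coordinates determine the old one, so the new space embeds in a Cantor set, and Lemma \ref{coordinates} applies. Note that $\beta$ is non-atomic, essentially free and of full support.

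(2) We construct an open set $O\subset\Om$ and a locally constant map $f:O\to Y$. Fix a countable dense set $D\subset Y$. Enumerate all triples $(N,W,b)$, where $N\subset\Om$ is clopen, $W\subset G$ is finite and nonempty, and $b\in D^W$. Start with $O_0=\emptyset$. At step $k$, with the triple $(N,W,b)$, consider the clopen set
\[
N'=\{\om\in N:g\om\notin O_{k-1}\mbox{ for all }g\in W\}.
\]
If it is empty, put $O_k=O_{k-1}$. Otherwise choose a nonempty clopen set $V\subset N'$ such that the sets $gV$, $g\in W$, are pairwise disjoint and $\beta(WV)\leq2^{-k-1}$. Put $O_k=O_{k-1}\cup WV$, and let $f=b(g)$ on $gV$. The union $O=\bigcup_kO_k$ satisfies $\beta(O)\leq\frac12$. Define the zero-dimensional $G$-space
\[
Z=\{(\om,a)\in\Om\times Y^G:a(g)=f(g\om)\mbox{ whenever }g\om\in O\}.
\]

We claim that $Z$ is minimal. Let $Q$ be a basic neighbourhood of $(\om,a)\in Z$, given by a clopen set $N\ni\om$ and open sets $Y_g\ni a(g)$, for $g$ in a finite set $W_0$. Put $W=\{g\in W_0:g\om\notin O\}$. After shrinking $N$, we may assume that $f$ is defined and equal to $a(g)$ on $gN$, for each $g\in W_0\setminus W$. If $W$ is empty, let $V=N$. Otherwise choose $b(g)\in D\cap Y_g$ for $g\in W$. At the step for $(N,W,b)$ the set $N'$ contained $\om$, so a set $V$ was chosen. In both cases $Q$ contains every point of $Z$ that lies above $V$. A nonempty closed invariant subset of $Z$ projects onto $\Om$, and so it meets $Q$. This proves the claim.

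(3) Define an equivariant Borel map $\Lambda:\Om\times Y\to Z$ by $\Lambda(\om,y)=(\om,a)$, where $a(g)=f(g\om)$ if $g\om\in O$, and $a(g)=gy$ otherwise. For a probability measure $\nu$ on $Y$, put $J(\nu)=\Lambda_*(\beta\times\nu)$. Since $\Lambda$ is continuous in $y$ for each $\om$, the affine map $J$ is continuous, by dominated convergence. By ergodicity, the orbit of $\beta$-almost every $\om$ leaves $O$, and above such $\om$ the map $\Lambda$ is injective. Therefore $J$ is injective, and for invariant $\nu$ the measure $J(\nu)$ is isomorphic to $\beta\times\nu$. In particular it is essentially free.

Let $(J(\nu_k),\rho_k)$ be an almost invariant sequence over $J(\cK)$. Let $\ol\rho_k$ be the average of $\rho_k\circ\Lambda$ over $\Om$. Then $(\nu_k,\ol\rho_k)$ is an almost invariant sequence over $\cK$, and Lemma \ref{gap} gives
\[
\|\rho_kJ(\nu_k)-J(\ol\rho_k\nu_k)\|\to0 .
\]
As $\cK$ is balanced and $J$ is continuous, $J(\cK)$ is balanced. Now apply Proposition \ref{removal} to $Z$ and $J(\cK)$.
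\end{proof}

\begin{corollary}\label{base}
If $G$ does not have property (T), then there is a free, minimal, zero-dimensional $G$-space with a unique invariant measure, such that this measure is not strongly ergodic.
\end{corollary}

\begin{proof}
Take $\nu$ from Proposition \ref{seed}. If $G$ is non-amenable, apply Proposition \ref{minimal_model} to $\{\nu\}$. The resulting measure has $\nu$ as a factor, so it is not strongly ergodic. If $G$ is amenable, apply Proposition \ref{removal} to $\{\nu\}$, and restrict to the support of the unique invariant measure. The support is minimal, because every nonempty closed invariant set carries an invariant measure.
\end{proof}

\section{Characterizing the simplices that a group realizes}\label{characterization}

The idea of the next construction is as follows. In a Bratteli--Vershik system, the path above a given level stays fixed for a long stretch of the orbit, while the lower edges run through their possible values in order. We imitate this by laying out the edges into a vertex of level $n+1$ along $[0,1]$, in their order, and letting a function $u_n$ select one of them. This function varies slowly along orbits, but much faster than $u_{n+1}$. To keep all constraints closed, the transition from one vertex to another is made gradually, through finitely many points of $\Delta_n$.

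In this section $\Om$ is a minimal zero-dimensional $G$-space with a unique invariant measure $\mu$, and $\mu$ is not strongly ergodic.

\begin{lemma}\label{slow}
Let $F\subset G$ be finite, let $\gamma>0$, and let $\cP$ be a finite clopen partition of $\Om$. There is a locally constant function $u:\Om\to[0,1]$ such that
\begin{enumerate}
\item $|u(s\om)-u(\om)|\leq\gamma$ for all $s\in F$ and $\om\in\Om$, and
\item $\big|\mu(P\cap u^{-1}(I))-\mu(P)|I|\big|\leq\gamma$ for all $P\in\cP$ and all intervals $I\subset[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $F$ is symmetric and contains $1$. Take sets $C_k$ with $\mu(gC_k\triangle C_k)\to0$ for all $g$ and $\mu(C_k)\to a\in(0,1)$. By approximation we may take them to be clopen. For a Borel set $B$ and a finitely supported probability $p$, we have
\[
\mu(C_k\cap B)=\int1_{C_k}\sum_gp(g)\,1_B\circ g\,d\mu+o(1).
\]
So \eqref{met} gives $\mu(C_k\cap B)\to a\mu(B)$.

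Fix $r$ with $\max(a,1-a)^r<\gamma/4$, and an integer $\ell\geq1/\gamma$. Choose $k_1,\dots,k_r$ one after another, each sufficiently large. Then the atoms $R_1,R_2,\dots$ of the partition generated by $C_{k_1},\dots,C_{k_r}$ have these properties:
\begin{itemize}
\item $\mu(R_i)<\gamma/3$ for all $i$;
\item $\sum_i|\mu(P\cap R_i)-\mu(P)\mu(R_i)|<\gamma/3$ for all $P\in\cP$;
\item outside a set of measure less than $\gamma/3$, the set $F^\ell\om$ lies in a single atom.
\end{itemize}
Let $u^\circ=\mu(R_1)+\dots+\mu(R_{i-1})$ on $R_i$. By the first two properties, $u^\circ$ satisfies (2) with $2\gamma/3$ in place of $\gamma$. Put
\[
u(\om)=\min\{u^\circ(g\om)+n\gamma:n\geq0,\ g\in F^n\}.
\]
Only $n\leq\ell$ matters here, so $u$ is locally constant, and it satisfies (1). It equals $u^\circ$ wherever $F^\ell\om$ lies in a single atom, and (2) follows.
\end{proof}

An extension of $\Om$ is {\em almost one-to-one} if the fibres over a residual set are single points.

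\begin{theorem}\label{extension}
For every simplex $K$, there is a minimal, zero-dimensional, almost one-to-one extension of $\Om$ whose simplex of invariant measures is affinely homeomorphic to $K$.
\end{theorem}

\begin{proof}
By Theorem \ref{LL} we may assume that $K=\varprojlim(\Delta_n,A_n)$. Put $\e_n=2^{-n}$ and $\eta_n=\e_n/(4|V_n|)$.

(1) {\em The order.} For $q\in\Delta_{n+1}$, cut $[0,1]$ into consecutive intervals labelled by vertices of $V_n$. First comes the skeleton: one interval of length $4\eta_n$ for each $j\in V_n$. Then comes one interval of length $(1-\e_n)(A_nq)_j$ for each $j$. In both parts we use a fixed ordering of $V_n$.

For $u\in[0,1]$, let $T_n(q,u)\in\Delta_n$ be the distribution of the label of a uniformly chosen point of $[u,u+\eta_n]$, taken modulo $1$. Replacing $q$ by $q'$ moves each endpoint by at most $\|q-q'\|$. Hence there is $L_n>0$ such that
\[
\|T_n(q,u)-T_n(q',u')\|\leq L_n\big(\|q-q'\|+|u-u'|\big),
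\]
and the following hold for every $j\in V_n$.
\begin{itemize}
\item[(a)] There is an interval $J_{n,j}$ of length $3\eta_n$ such that $T_n(q,u)=j$ for all $u\in J_{n,j}$ and all $q$.
\item[(b)] For each $q$ there is a possibly empty interval $J_{n,j}(q)$, of length at least $(1-\e_n)(A_nq)_j-3\eta_n$, such that $T_n(q',u)=j$ whenever $u\in J_{n,j}(q)$ and $\|q'-q\|\leq\eta_n$.
\end{itemize}

(2) {\em The space.} Start with $F_1=\{1\}$, $\delta_1=1$ and $\cP_1=\{\Om\}$. Given $F_n$, $\delta_n$ and $\cP_n$, we make these choices in turn.
\begin{itemize}
\item Choose a finite $\delta_n/4$-dense set $D_n\subset\Delta_n$ that contains $V_n$. Let $\tau_n(q,u)$ be a point of $D_n$ nearest to $T_n(q,u)$. Then (a) and (b) hold for $\tau_n$ as well.
\item Choose $\gamma_n>0$ with $L_n\gamma_n\leq\delta_n/4$ and $\gamma_n<\eta_n\mu(P)$ for all $P\in\cP_n$. In particular $|\cP_n|\gamma_n<\eta_n$. Let $u_n$ be given by Lemma \ref{slow} for $F_n$, $\gamma_n$ and $\cP_n$.
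\item Choose a finite clopen partition $\cP_{n+1}$ refining $\cP_n$, with atoms of diameter less than $1/n$, such that $u_i\circ g$ is constant on each atom for $i\leq n$ and $g\in F_n$.
\item By \eqref{met}, choose a finitely supported probability $p_n$ on $G$ with
\begin{equation}\label{average}
\int\sum_{P\in\cP_{n+1}}\Big|\sum_gp_n(g)1_P(g\om)-\mu(P)\Big|\,d\mu(\om)\leq\eta_n .
\end{equation}
\item Choose a finite set $F_{n+1}$ containing $F_n$ and the support of $p_n$, in such a way that $\bigcup_nF_n=G$. Put $\delta_{n+1}=\min\{\eta_n,\delta_n/(4L_n)\}$.
\end{itemize}
Let $X$ be the set of points $(\om,(v_n)_n)$ of $\widehat X=\Om\times\prod_nD_n^G$ that satisfy, for every $n$, the conditions
\begin{align}
&v_n(g)=\tau_n\big(v_{n+1}(g),u_n(g\om)\big)&&(g\in G),\tag{R$_n$}\\
&\|v_n(sg)-v_n(g)\|\leq\delta_n&&(g\in G,\ s\in F_n).\tag{S$_n$}
\end{align}
Each condition defines a closed invariant set. Moreover, (R$_n$) and (S$_{n+1}$) together imply (S$_n$), because $L_n(\delta_{n+1}+\gamma_n)+\delta_n/2\leq\delta_n$.

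(3) {\em The transition estimates.} For $m\in M(\widehat X)$, put $\ol v_n(m)=\int v_n(1)\,dm\in\Delta_n$. The projection of $m$ to $\Om$ is $\mu$. Let $H:D_{n+1}\times\Om\to[0,1]$ be constant on the atoms of $\cP_{n+1}$ in its second variable. By \eqref{average},
\begin{equation}\label{independence}
\Big|\int\sum_gp_n(g)H(v_{n+1}(1),g\om)\,dm-\iint H(v_{n+1}(1),\om')\,d\mu(\om')\,dm\Big|\leq\eta_n .
\end{equation}

Suppose that (R$_n$) and (S$_{n+1}$) hold $m$-almost everywhere. If $g\in F_{n+1}$ and $u_n(g\om)\in J_{n,j}(v_{n+1}(1))$, then $v_n(g)=j$ by (b). We now use invariance, then \eqref{independence}, and then Lemma \ref{slow}(2) summed over $\cP_n$:
\begin{align*}
m\big(v_n(1)=j\big)&=\sum_gp_n(g)\,m\big(v_n(g)=j\big)\\
&\geq\int\mu\big(u_n^{-1}J_{n,j}(v_{n+1}(1))\big)\,dm-\eta_n\\
&\geq(1-\e_n)\big(A_n\ol v_{n+1}(m)\big)_j-5\eta_n .
\end{align*}
The $j$-th entry of $\ol v_n(m)$ is at least the left side. Summing over $j$, we obtain
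\begin{equation}\label{transition}
m\big(v_n(1)\in V_n\big)\geq1-3\e_n,\qquad\|\ol v_n(m)-A_n\ol v_{n+1}(m)\|\leq5\e_n .
\end{equation}
For $m\in M(X)$ this holds for all $n$. So the limits
\[
\Theta(m)_n=\lim_{N\to\infty}A_n\cdots A_{N-1}\ol v_N(m)
\]
exist, uniformly in $m$. They define a continuous affine map $\Theta:M(X)\to K$ with $\|\Theta(m)_n-\ol v_n(m)\|\leq10\e_n$.

(4) {\em The map $\Theta$ is onto.} Let $(r_n)\in K$ and fix $N$. Choose $\om$ with law $\mu$ and, independently, a vertex $j\in V_N$ with law $r_N$. Let $v_N$ be constantly equal to $j$. For $n>N$ let $v_n$ be constantly equal to some fixed vertex, and for $n<N$ define $v_n$ by (R$_n$). The law $m_N$ of this point is invariant. It satisfies (R$_n$) for $n<N$, and (S$_n$) for all $n$, by downward induction. As $\ol v_N(m_N)=r_N$, estimate \eqref{transition} gives $\|\ol v_n(m_N)-r_n\|\leq10\e_n$ for $n\leq N$. Any cluster point $m$ of $(m_N)$ is carried by $X$ and satisfies this inequality for all $n$. Hence $\Theta(m)=(r_n)$. In particular, $X$ is nonempty.

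(5) {\em The map $\Theta$ is one-to-one.} A {\em cylinder of level $k$} is a subset $Q\subset X$ defined by prescribing the atom of $\cP_k$ that contains $\om$, and the values $v_i(g)$ for $i\leq k$ and $g\in F_k$. Every clopen subset of $X$ is a finite disjoint union of cylinders. Fix such a $Q$, and let $m\in M(X)$ and $n\geq k$.

Let $E_n$ be the event that $v_{n+1}(g)\in V_{n+1}$ for all $g\in F_k$. By \eqref{transition} and invariance, $m(E_n)\geq1-3|F_k|\e_{n+1}$. Distinct vertices are at distance $2$, so on $E_n$ all these values coincide, by (S$_{n+1}$).

For $j\in V_{n+1}$, let $H_{n,j}$ be the set of $\om$ in the prescribed atom for which the rules (R$_n$), \dots, (R$_1$), started from $v_{n+1}(g)=j$ for all $g\in F_k$, produce the prescribed values. This set is a union of atoms of $\cP_{n+1}$. Put
\[
H(q,\om)=\sum_{j\in V_{n+1}}q_j\,1_{H_{n,j}}(\om).
\]
Then $1_Q=H(v_{n+1}(1),\om)$ on $E_n$. By invariance, the integral of the right side equals
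\[
\int\sum_gp_n(g)H(v_{n+1}(g),g\om)\,dm .
\]
Since $H$ is $1$-Lipschitz in $q$, replacing $v_{n+1}(g)$ by $v_{n+1}(1)$ changes this by at most $\delta_{n+1}$. Then \eqref{independence} yields
\[
\Big|m(Q)-\sum_j\ol v_{n+1}(m)_j\,\mu(H_{n,j})\Big|\leq3|F_k|\e_{n+1}+\delta_{n+1}+\eta_n .
\]
It follows that $m(Q)=\lim_n\sum_j\Theta(m)_{n+1,j}\,\mu(H_{n,j})$. So $\Theta(m)$ determines $m$, and $\Theta$ is an affine homeomorphism.

(6) {\em Minimality.} Let $m\in M(X)$, and let $Q$ be a cylinder of level $k$ with $m(Q)>0$. We claim that $Q$ contains all points of $X$ above some nonempty open subset of $\Om$.

For large $n$ the set $Q\cap E_n$ is nonempty. So some $H_{n,j}$ is nonempty, and it contains an atom $P\in\cP_{n+1}$. Let $I$ be the middle third of the skeleton interval $J_{n+1,j}$, and put $P'=P\cap u_{n+1}^{-1}(I)$. This set is clopen, and $\mu(P')\geq\eta_{n+1}\mu(P)-\gamma_{n+1}>0$. If $\om\in P'$ and $g\in F_k$, then $u_{n+1}(g\om)\in J_{n+1,j}$, because $\gamma_{n+1}<\eta_{n+1}$. By (a), every point of $X$ above $\om$ has $v_{n+1}(g)=j$ for all $g\in F_k$. As $\om\in H_{n,j}$, every such point lies in $Q$. This proves the claim.

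A nonempty closed invariant subset of $X$ projects onto $\Om$. By the claim it meets every cylinder of positive $m$-measure, and so it contains the support of $m$. Hence all invariant measures have the same support $X_0$, the space $X_0$ is minimal, and $M(X_0)=M(X)$.

Finally, every nonempty open subset of $\Om$ lies below cylinders of arbitrarily small diameter that meet $X_0$. So the claim shows that, for each $\e>0$, the points of $\Om$ whose fibres have diameter less than $\e$ contain a dense open set. By Baire's theorem, $X_0\to\Om$ is almost one-to-one.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $G$ be a countably infinite group, and let $K$ be a nonempty metrizable Choquet simplex. Then $K$ is affinely homeomorphic to the simplex of invariant probability measures of a free minimal action of $G$ on the Cantor set if and only if $G$ does not have property (T) or $K$ is a Bauer simplex.
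\end{theorem}

\begin{proof}
The condition is necessary by Theorem \ref{GW}. If $G$ does not have property (T), apply Theorem \ref{extension} to the space given by Corollary \ref{base}. An extension of a free action is free, so $G$ realizes $K$. If $G$ has property (T), then it is non-amenable, being infinite. Propositions \ref{bauer} and \ref{minimal_model} then show that $G$ realizes every Bauer simplex.
\end{proof}

\section{Property (T) and extensions of odometers}

Theorem \ref{main} shows that minimal actions alone detect property (T). Recall that the Poulsen simplex is the nontrivial simplex whose extreme points are dense.

\begin{corollary}
For a countably infinite group $G$, the following are equivalent.
\begin{enumerate}
\item The group $G$ does not have property (T).
\item Some free minimal action of $G$ on the Cantor set has a non-ergodic invariant measure that is a limit of ergodic ones.
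\item The group $G$ realizes the Poulsen simplex.
\end{enumerate}
\end{corollary}

Finite dimensional simplices are Bauer simplices, so we also obtain the following.

\begin{corollary}
For every countably infinite group $G$ and every integer $r\geq1$, there is a free minimal action of $G$ on the Cantor set with exactly $r$ ergodic invariant probability measures.
\end{corollary}

For some groups the base space in Theorem \ref{extension} is explicit, and Section \ref{balanced_section} is not needed.

\begin{example}
Let $G$ be a residually finite group with a surjective homomorphism $\chi:G\to\Z$; for instance, $G$ may be a free group or the fundamental group of a closed orientable surface of positive genus. Choose decreasing normal subgroups $N_k\subset\chi^{-1}(2^k\Z)$ of finite index with trivial intersection. The odometer $\Om=\varprojlim G/N_k$ is free, minimal and uniquely ergodic. The clopen sets on which $\chi$ takes one of the values $0,\dots,2^{k-1}-1$ modulo $2^k$ have measure $\frac12$ and are asymptotically invariant. So Haar measure is not strongly ergodic. By Theorem \ref{extension}, every simplex is realized by a minimal almost one-to-one extension of this one odometer.
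\end{example}

\end{document}
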